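\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}

\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\f{\varphi}
\def\p{\partial}
\def\ddb{i\partial\bar\partial}
\def\CC{\mathbb{C}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rea}{Re}

\title[Constant scalar curvature on pseudoconvex domains]{Complete K\"ahler metrics of constant scalar curvature \\ on pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Dirichlet problem at infinity for K\"ahler metrics of constant negative scalar curvature. On a smooth bounded strictly pseudoconvex domain, every H\"older function on the boundary is the boundary value of the Ricci potential of exactly one complete K\"ahler metric of scalar curvature $-n$. We also prove existence, with continuous data, on every bounded pseudoconvex domain. These results extend theorems of Cheng--Yau and Mok--Yau on K\"ahler--Einstein metrics and answer a question of Sha.
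\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 32Q15, 32T15, 53C55}

\section{Introduction}

Let $\omega=i g_{j\bar k}\,dz^{j}\wedge d\bar z^{k}$ be a K\"ahler metric on a connected complex manifold $M$ of dimension $n\geq 2$. We write $\Delta=\tr_{\omega}\ddb$ for its Laplacian and $S=\tr_{\omega}\Ric(\omega)$ for its scalar curvature. A smooth real function $h$ is a {\em Ricci potential} of $\omega$ if
\begin{equation}\label{eq}
\Ric(\omega)+\omega \,=\, \ddb h \,.
\end{equation}
The trace of~\eqref{eq} reads $S+n=\Delta h$. Thus $\omega$ has constant scalar curvature $-n$ precisely when
\begin{equation}\label{eq1}
\Delta h \,=\, 0 \,.
\end{equation}
We call $(\omega,h)$ a {\em complete solution} if $\omega$ is complete and~\eqref{eq} and~\eqref{eq1} hold. The metric of a complete solution is Einstein if and only if $h$ is pluriharmonic, which is always the case when $M$ is compact.

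On a smooth bounded strictly pseudoconvex domain $\Omega\subset\CC^{n}$, Cheng and Yau~\cite{cy} constructed the unique complete K\"ahler metric $\omega_{0}$ with $\Ric(\omega_{0})=-\omega_{0}$. Mok and Yau~\cite{my} extended their theorem to all bounded pseudoconvex domains. For constant scalar curvature, the results we know of on such domains are rigidity theorems. Sha~\cite{sha} gave conditions under which a constant scalar curvature perturbation of a complete K\"ahler--Einstein metric is again Einstein. He also proved that the Bergman metric of a strictly pseudoconvex domain is Einstein if its scalar curvature is constant. He asked whether such a domain can carry a complete K\"ahler metric of constant scalar curvature which is not Einstein.

Since $h$ is harmonic, the natural problem is to prescribe its values at infinity. This is a fourth order problem for the K\"ahler potential, and our main result solves it for data of any size.

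\begin{teo}\label{main}
Let $\Omega\subset\CC^{n}$ be a bounded strictly pseudoconvex domain with smooth boundary and let $f$ be a H\"older continuous function on $\p\Omega$. There is exactly one complete solution $(\omega_{f},h_{f})$ on $\Omega$ such that $h_{f}\in C(\overline\Omega)$ and $h_{f}=f$ on $\p\Omega$. Moreover, $\omega_{f}=\omega_{0}+\ddb\f$ with $\f\in C(\overline\Omega)$ and $\f=f$ on $\p\Omega$, and $|\omega_{f}-\omega_{0}|_{\omega_{0}}\to0$ at $\p\Omega$.
\end{teo}

Uniqueness holds among all complete metrics, with no assumption on their curvature or their asymptotics. It implies that $\omega_{f}=\omega_{f'}$ if and only if $f-f'$ is the boundary value of a pluriharmonic function. So these metrics are parametrized by H\"older functions on $\p\Omega$ modulo pluriharmonic boundary values, and the Cheng--Yau metric is the origin of this space.

Existence does not require any regularity of the boundary. We say that $q\in\p\Omega$ is a {\em peak point} if some $\chi\in C(\overline\Omega)$ is plurisubharmonic in $\Omega$, vanishes at $q$ and is negative elsewhere.

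\begin{teo}\label{general}
Let $\Omega\subset\CC^{n}$ be a bounded pseudoconvex domain and let $f\in C(\p\Omega)$. There is a complete solution $(\omega,h)$ on $\Omega$ such that $h$ is bounded and $h(z)\to f(q)$ as $z\to q$, for every peak point $q$.
\end{teo}

Strictly pseudoconvex boundary points are peak points, and every bounded domain with $C^{2}$ boundary has some. We obtain the following answer to Sha's question.

\begin{cor}\label{answer}
Every bounded pseudoconvex domain in $\CC^{n}$, $n\geq2$, with $C^{2}$ boundary carries an infinite dimensional family of complete K\"ahler metrics of constant scalar curvature which are not Einstein.
\end{cor}

We leave open whether uniqueness persists for merely continuous data, or on weakly pseudoconvex domains. Both theorems rest on an a priori estimate in which completeness is the only geometric assumption on the unknown metric.

\begin{teo}\label{est}
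Let $(M,\omega_{0})$ be a complete K\"ahler manifold of bounded curvature with $\Ric(\omega_{0})=-\omega_{0}$. Let $(\omega,h)$ be a complete solution on $M$ with $|h|\leq K$. Then $\omega=\omega_{0}+\ddb\f$, where $\f=h+\log(\omega^{n}/\omega_{0}^{n})$, and
$$
|\f|\leq K\,,\qquad C^{-1}\omega_{0}\leq\omega\leq C\omega_{0}\,,\qquad |\nabla^{k}\f|+|\nabla^{k}h|\leq C_{k}\quad(k\geq1)\,.
$$
Derivatives and norms are those of $\omega_{0}$, and the constants depend only on $(M,\omega_{0})$, $K$ and $k$.
\end{teo}

This is a noncompact counterpart of the estimates of Chen and Cheng~\cite{cc}. We use their identity~\eqref{c1} and their idea of absorbing the Ricci tensor with it, but we replace their integral estimates by the maximum principle. To localize a gradient estimate of Yau's type~\cite{yau}, we use the technique of Catino~\cite{cat}, in which the Laplacian comparison comes from a Bakry--\'Emery bound supplied by the equation. As in~\cite{cmm}, we combine it with point selection. Equation~\eqref{eq} involves only the complex Hessian of $h$, so here the Bakry--\'Emery bound appears only after a conformal change, of the kind studied in~\cite{sturm,cmt}. This step is carried out in the appendix.

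\section{Proof of Theorem~\ref{est}}\label{sec:est}

Let $(\omega,h)$ be a complete solution with $|h|\leq K$. Unless we say otherwise, $c$ and $C$ are positive constants depending only on $n$ and $K$. We compute in a unitary frame of $\omega$, and subscripts denote covariant derivatives.

Set $w=|\p h|^{2}$. By~\eqref{eq} and~\eqref{eq1}, the Bochner formula gives
$$
\Delta w \,=\, |h_{jk}|^{2}+|h_{j\bar k}|^{2}-w+h_{j\bar k}h_{\bar j}h_{k}\,,
\qquad w_{j}\,=\,h_{jk}h_{\bar k}+h_{j\bar k}h_{k}\,.
$$
Let $Q=e^{-h/2}w$, $E_{jk}=h_{jk}-\tfrac12h_{j}h_{k}$ and $D^{2}=|E_{jk}|^{2}+|h_{j\bar k}|^{2}$. The terms $h_{j\bar k}h_{\bar j}h_{k}$ cancel in $\Delta Q$, and we find
\begin{equation}\label{c1}
\Delta Q \,=\, e^{-h/2}\big(\Delta w-\Rea(w_{j}h_{\bar j})+\tfrac14w^{2}\big)\,=\,e^{-h/2}\big(D^{2}-w\big)\,.
\end{equation}
Moreover $Q_{j}=e^{-h/2}(E_{jk}h_{\bar k}+h_{j\bar k}h_{k})$, so that $|\p Q|\leq e^{-h/2}\sqrt{2w}\,D$. The function $\phi=h^{2}+8K^{2}+1$ satisfies $\Delta\phi=2w$ and $|\p\phi|\leq2K\sqrt w$. Therefore
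\begin{eqnarray*}
\Delta(\phi Q) &\geq& e^{-h/2}\big(\phi D^{2}-\phi w+2w^{2}-4\sqrt2\,KwD\big)\\
&\geq& e^{-h/2}\big(D^{2}+w^{2}-\phi w\big)\,.
\end{eqnarray*}
Since $|\Ric|^{2}=n+|h_{j\bar k}|^{2}\leq n+D^{2}$, the function $P=1+\phi Q\geq1$ satisfies
\begin{equation}\label{c2}
\Delta P \,\geq\, c\,\big(|\Ric|^{2}+P^{2}\big)-CP\,.
\end{equation}
This is the hypothesis of Proposition~\ref{app}. We conclude that $P\leq C$ and that the following maximum principle holds on $(M,\omega)$: for smooth $v\geq0$ and constants $a,b>0$,
\begin{equation}\label{mp}
\Delta v\geq v(av-b)\ \hbox{ on }\{av>b\}\qquad\Longrightarrow\qquad av\leq b\ \hbox{ on }M\,.
\end{equation}
Taking $v=e^{\lambda u}$ with $\lambda>0$, we get in particular
\begin{equation}\label{mp1}
\Delta u\geq a\,e^{\lambda u}-b\ \hbox{ on }M\qquad\Longrightarrow\qquad a\,e^{\lambda u}\leq b\ \hbox{ on }M\,.
\end{equation}
The same principles hold for any complete Einstein metric, by Proposition~\ref{app} with $P\equiv1$. We also note that $W=e^{P}$ satisfies $\Delta W\geq c\,(|\Ric|^{2}+|\p W|^{2})-C$. By Young's inequality,
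\begin{equation}\label{c3}
0\leq W\leq C\,,\qquad \Delta W\,\geq\,|\Ric|+2|\p W|-C\,.
\end{equation}

Next we estimate the potential. Let $\omega_{0}$ be any complete K\"ahler metric on $M$ with $\Ric(\omega_{0})=-\omega_{0}$, and let $\f=h+\log(\omega^{n}/\omega_{0}^{n})$. By~\eqref{eq},
\begin{equation}\label{ma}
\omega\,=\,\omega_{0}+\ddb\f\,,\qquad \omega^{n}\,=\,e^{\f-h}\,\omega_{0}^{n}\,.
\end{equation}
The arithmetic--geometric mean inequality gives
$$
\Delta(-\f)=\tr_{\omega}\omega_{0}-n\geq n\,e^{(-\f-K)/n}-n\,,\qquad
\Delta_{\omega_{0}}\f=\tr_{\omega_{0}}\omega-n\geq n\,e^{(\f-K)/n}-n\,.
$$
We apply~\eqref{mp1} for $\omega$ to the first inequality and for $\omega_{0}$ to the second, and obtain
\begin{equation}\label{c4}
|\f|\,\leq\,K\,.
\end{equation}
No bound on the curvature of $\omega_{0}$ has been used so far.

Now let $\sigma$ be a K\"ahler metric on $M$ whose bisectional curvature is at most $B\geq0$, and set $T=\tr_{\omega}\sigma$. Suppose that there is a bounded smooth function $\chi$ with $\Delta\chi\geq T-n$. The Chern--Lu inequality~\cite{lu} gives $\Delta\log T\geq-|\Ric|-BT$. By~\eqref{c3}, the function $u=\log T+(B+1)\chi+W$ satisfies
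$$
\Delta u\,\geq\,T-C'\,\geq\,c'e^{u}-C'\,,
$$
where $c'$ and $C'$ depend also on $B$ and $\sup|\chi|$. From~\eqref{mp1} we deduce
\begin{equation}\label{c5}
\tr_{\omega}\sigma\,\leq\,C(n,K,B,\sup|\chi|)\,.
\end{equation}
If $\omega_{0}$ has bounded curvature, we may take $\sigma=\omega_{0}$ and $\chi=-\f$. This bounds $\omega$ from below by a multiple of $\omega_{0}$. Since $\omega^{n}\leq e^{2K}\omega_{0}^{n}$, the two metrics are uniformly equivalent.

The higher order estimates are local. In a holomorphic chart, $U=\log\det(g_{j\bar k})+h$ is a K\"ahler potential of $\omega$, and
\begin{equation}\label{loc}
\det(U_{j\bar k})\,=\,e^{U-h}\,,\qquad U^{j\bar k}h_{j\bar k}\,=\,0\,.
\end{equation}
Suppose that on a ball $U$ and $h$ are bounded and $(U_{j\bar k})$ is pinched between two positive constants. Then $U$ has an interior $C^{1}$ bound, and $h$ has an interior H\"older bound by the Krylov--Safonov theorem. Wang's theorem~\cite{wang} gives an interior $C^{2,\gamma}$ bound, for some $\gamma>0$, for solutions of the complex Monge--Amp\`ere equation with bounded Laplacian and positive H\"older right hand side. It applies to $U$. Schauder estimates, applied alternately to the two equations in~\eqref{loc}, then bound all derivatives of $U$ and $h$ on a smaller ball (see also~\cite[Proposition 1.1]{cc}).

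Finally, an Einstein metric $\omega_{0}$ of bounded curvature has bounded derivatives of curvature~\cite{shi}. By~\cite{wy}, every point of $M$ is then the image of the origin under a locally biholomorphic map from a fixed ball, such that the pull-back of $\omega_{0}$ is uniformly equivalent to the Euclidean metric and has uniformly bounded derivatives of each order. In these charts $U=\f+\log\det(g_{0,j\bar k})$, and the local estimate applies uniformly. This proves Theorem~\ref{est}.

\section{Proof of Theorem~\ref{main}}\label{sec:main}

Let $\rho$ be a smooth defining function of $\Omega$, strictly plurisubharmonic on $\overline\Omega$. Set $t=-\rho$ and
$$
\omega_{\rho}\,=\,-\ddb\log t\,=\,t^{-1}\,\ddb\rho+i\,\p\log t\wedge\bar\p\log t\,.
$$
We use the following facts from~\cite{cy} (see also~\cite{lm}). The metrics $\omega_{0}$ and $\omega_{\rho}$ are uniformly equivalent, and
\begin{equation}\label{asy}
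|\omega_{0}-(n+1)\,\omega_{\rho}|_{\omega_{0}}\to0\quad\hbox{at }\p\Omega\,.
\end{equation}
Both metrics have bounded geometry: every point is the center of a holomorphic chart, defined on a fixed ball, in which they are uniformly equivalent to the Euclidean metric and have uniformly bounded derivatives of each order.

It follows that, after shrinking the ball, the derivatives of $\log t$ of each positive order are uniformly bounded in these charts. If $\omega_{E}=\ddb|z|^{2}$ is the Euclidean metric of $\CC^{n}$, we also have
\begin{equation}\label{size}
\omega_{0}\geq c\,t^{-1}\omega_{E}\,,\qquad \omega_{0}^{n}\leq C\,t^{-n-1}\omega_{E}^{n}\,.
\end{equation}
In this section constants may depend on $\Omega$ and $f$. Fix $\gamma\in(0,1)$, let $C^{k,\gamma}$ be the uniform H\"older space defined by the charts, and set $C^{k,\gamma}_{\beta}=t^{\beta}C^{k,\gamma}$. The inclusion $C^{k+1,\gamma}_{\beta'}\subset C^{k,\gamma}_{\beta}$ is compact if $\beta'>\beta$.

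\begin{lem}\label{lin}
Let $\sigma$ be a Hermitian metric on $\Omega$, uniformly equivalent to $\omega_{0}$ and with bounded derivatives of each order in the charts. Let $\Delta_{\sigma}=\tr_{\sigma}\ddb$ and $\kappa\in\{0,1\}$.
\begin{itemize}
\item[(a)] If $0<\beta<1$, then $\Delta_{\sigma}-\kappa:C^{k+2,\gamma}_{\beta}\to C^{k,\gamma}_{\beta}$ is an isomorphism. The norm of its inverse is controlled by the bounds on $\sigma$.
\item[(b)] Let $0<\beta<1$, $u\in C^{2}(\Omega)$ and $(\Delta_{\sigma}-\kappa)u\in C^{k,\gamma}_{\beta}$. If $u\to0$ at $\p\Omega$, or if $\kappa=1$ and $u$ is bounded, then $u\in C^{k+2,\gamma}_{\beta}$.
\item[(c)] If $|\sigma-\omega_{0}|_{\omega_{0}}\to0$ and $u\to0$ at $\p\Omega$, then {\rm(b)} holds for all $0<\beta<n$.
\end{itemize}
\end{lem}

\begin{proof}
For every real $\beta$ we have
\begin{equation}\label{bar}
\ddb\,t^{\beta}\,=\,\beta t^{\beta}\big(\beta\,i\,\p\log t\wedge\bar\p\log t-\omega_{\rho}\big)\,,\qquad
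0\leq i\,\p\log t\wedge\bar\p\log t\leq\omega_{\rho}\,.
\end{equation}
For $0<\beta<1$ this gives $\Delta_{\sigma}t^{\beta}\leq-c\,t^{\beta}$ on $\Omega$. We solve the equation with zero boundary values on an exhaustion of $\Omega$ and use a multiple of $t^{\beta}$ as a barrier. Together with Schauder estimates, this gives surjectivity and the bound in (a). Injectivity follows from the maximum principle.

In (b), subtracting the solution given by (a), we may assume $(\Delta_{\sigma}-\kappa)u=0$. If $u\to0$ at $\p\Omega$, then $u=0$. Suppose that $\kappa=1$ and $u$ is bounded. By~\eqref{bar}, $\Delta_{\sigma}t^{-\eps}\leq t^{-\eps}$ for small $\eps>0$. Hence $|u|\leq\eps't^{-\eps}$ for every $\eps'>0$, and again $u=0$.

For (c), note that~\eqref{bar} gives $\Delta_{\omega_{\rho}}t^{\beta}\leq-\beta(n-\beta)t^{\beta}$. By~\eqref{asy}, we have $\Delta_{\sigma}t^{\beta}\leq-c\,t^{\beta}$ on some collar $\{t\leq t_{0}\}$. The maximum principle on the collar gives $|u|\leq Ct^{\beta}$, and Schauder estimates give the rest.
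\end{proof}

Choose $\delta\in(0,1/2)$ such that $f\in C^{2\delta}(\p\Omega)$, and extend $f$ to a function in $C^{2\delta}(\overline\Omega)$. By~\eqref{size}, the oscillation of $f$ on a unit ball of $\omega_{0}$ is at most $Ct^{\delta}$. By bounded geometry, there is a uniformly locally finite partition of unity $\{\chi_{\nu}\}$, with uniformly bounded derivatives, subordinate to unit balls with centers $x_{\nu}$. The function $\tilde f=\sum_{\nu}f(x_{\nu})\chi_{\nu}$ satisfies
\begin{equation}\label{ext}
|\tilde f-f|\leq Ct^{\delta}\,,\qquad|\nabla^{k}\tilde f|\leq C_{k}\,t^{\delta}\quad(k\geq1)\,.
\end{equation}

Let $s\in[0,1]$, and let $(\omega,h)$ be any complete solution with $h\in C(\overline\Omega)$ and $h=sf$ on $\p\Omega$. We claim that, with $\f$ as in~\eqref{ma},
\begin{equation}\label{wei}
\|h-s\tilde f\|_{C^{k,\gamma}_{\delta}}+\|\f-s\tilde f\|_{C^{k,\gamma}_{\delta}}\,\leq\,C_{k}\,,
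\end{equation}
where $C_{k}$ is independent of $s$ and of the solution. Indeed, $|h|\leq\max_{\p\Omega}|f|$ by the maximum principle, so the estimates of Theorem~\ref{est} hold uniformly. Since $\Delta(h-s\tilde f)=-s\Delta\tilde f$, the bound for $h$ follows from~\eqref{ext} and Lemma~\ref{lin}. For $\f$, define a Hermitian metric $\sigma$ by
$$
(\sigma^{j\bar k})\,=\,\int_{0}^{1}\big(g_{0,j\bar k}+\tau\f_{j\bar k}\big)^{-1}d\tau\,.
$$
Then $\Delta_{\sigma}\f=\log(\omega^{n}/\omega_{0}^{n})=\f-h$, and therefore
$$
(\Delta_{\sigma}-1)(\f-s\tilde f)\,=\,s\tilde f-h-s\Delta_{\sigma}\tilde f\,.
$$
The function $\f-s\tilde f$ is bounded, so Lemma~\ref{lin} completes the proof of~\eqref{wei}. In particular, the last assertion of Theorem~\ref{main} holds for every solution.

We now count the solutions. Put $\beta=\delta/2$. For $(s,\psi)\in[0,1]\times C^{4,\gamma}_{\beta}$, let
$$
\f=s\tilde f+\psi\,,\qquad\omega=\omega_{0}+\ddb\f\,,\qquad h=\f-\log(\omega^{n}/\omega_{0}^{n})\,.
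$$
Consider the open set on which $\omega$ is bounded below by a positive multiple of $\omega_{0}$. There $\omega$ is complete, $h$ is a Ricci potential of $\omega$, and $h$ has boundary value $sf$. On this set define
$$
\Phi(s,\psi)\,=\,\Delta h\,=\,S(\omega)+n\,.
$$
This is a smooth map into $C^{0,\gamma}_{\beta}$, because it depends only on $\ddb\f\in C^{2,\gamma}_{\beta}$ and vanishes when $\ddb\f=0$. Let $Z=\Phi^{-1}(0)$. Its elements are smooth, by elliptic regularity for~\eqref{loc}. By Theorem~\ref{est} and~\eqref{wei}, the fiber $Z_{s}$ is in bijection with the set of complete solutions with boundary value $sf$, and $Z$ is compact.

At a point of $Z$, the derivative of $\Phi$ in the second variable is
$$
Lu\,=\,\Delta(1-\Delta)u-h_{k\bar j}u_{j\bar k}\,=\,-\Delta^{2}u-R_{k\bar j}u_{j\bar k}\,.
$$
By Lemma~\ref{lin}, $\Delta(1-\Delta):C^{4,\gamma}_{\beta}\to C^{0,\gamma}_{\beta}$ is an isomorphism. By~\eqref{ext} and~\eqref{wei}, the map $u\mapsto h_{k\bar j}u_{j\bar k}$ is bounded from $C^{4,\gamma}_{\beta}$ to $C^{2,\gamma}_{\beta+\delta}$, hence compact into $C^{0,\gamma}_{\beta}$. So $L$ is Fredholm of index zero.

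We show that $L$ is injective. Suppose that $Lu=0$ and $u\in C^{4,\gamma}_{\beta'}$ with $0<\beta'\leq n/2$. Then $v=(1-\Delta)u$ tends to zero at $\p\Omega$, and $\Delta v\in C^{2,\gamma}_{\beta'+\delta}$. Since $\beta'+\delta<n$, two applications of Lemma~\ref{lin}(c) give $u\in C^{4,\gamma}_{\beta'+\delta}$. After finitely many steps, $u\in C^{4,\gamma}_{\beta'}$ for some $\beta'>n/2$. By~\eqref{size}, $u$ and its first four derivatives are then square integrable.

As the scalar curvature is constant, $-L$ is the Lichnerowicz operator $u\mapsto u_{\bar j\bar kkj}$. Since $\omega$ is complete, we may integrate by parts and obtain
$$
0\,=\,-\int_{\Omega}u\,Lu\;\omega^{n}\,=\,\int_{\Omega}|u_{\bar j\bar k}|^{2}\,\omega^{n}\,.
$$
Thus the vector field $g^{j\bar k}u_{\bar k}\,\p/\p z^{j}$ is holomorphic. By~\eqref{size}, its components tend to zero at $\p\Omega$, so it vanishes. Hence $u$ is constant, and $u=0$.

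Therefore $L$ is an isomorphism, and by the implicit function theorem the projection $Z\to[0,1]$ is a local homeomorphism. Since $Z$ is compact, the number of points of $Z_{s}$ is finite and independent of $s$. For $s=0$ the maximum principle gives $h=0$, and then~\eqref{c4} gives $\f=0$. So $Z_{0}$ consists of exactly one point, and so does $Z_{1}$. This proves Theorem~\ref{main}.

\section{Proof of Theorem~\ref{general} and Corollary~\ref{answer}}

Following Mok and Yau~\cite{my}, we exhaust the domain and obtain completeness of the limit from the growth of its K\"ahler potential. We first need a gradient estimate for the potential.

\begin{lem}\label{pot}
Let $(\omega,h)$ be a complete solution with $|h|\leq K$, and suppose that $\omega=\ddb U$ with $U\geq1$. Then $|\p\log U|\leq C(n,K)$.
\end{lem}

\begin{proof}
Let $Y=|\p U|^{2}$. Since $\Delta U=n$ and $U_{j\bar k}=g_{j\bar k}$, we have
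$$
\Delta Y\geq|U_{jk}|^{2}-|\Ric|\,Y\,,\qquad Y_{j}-U_{j}=U_{jk}U_{\bar k}\,.
$$
The second relation gives $Y|U_{jk}|^{2}\geq|\p Y|^{2}-2\Rea\langle\p Y,\p U\rangle$. Hence, where $Y>0$,
$$
\Delta\log Y\,\geq\,-|\Ric|-2Y^{-1}\Rea\langle\p\log Y,\p U\rangle\,.
$$
Let $W$ be as in~\eqref{c3}, and set $v=e^{W}Y/U^{2}$ and $u=\log v$. Then
$$
\p\log Y=\p u+2\,\p U/U-\p W\,,\qquad\Delta(-2\log U)=2Y/U^{2}-2n/U\,.
$$
At points where $Y\geq1$ we obtain
$$
\Delta u\,\geq\,2Y/U^{2}-2n-4-2|\p u|+\big(\Delta W-|\Ric|-2|\p W|\big)\,\geq\,2Y/U^{2}-2|\p u|-C\,.
$$
At such points $\Delta v=v(\Delta u+|\p u|^{2})\geq v(av-b)$, with $a=2e^{-\sup W}$ and $b=C+2$. If $av>b$, then $Y>U^{2}\geq1$. So~\eqref{mp} applies and bounds $v$.
\end{proof}

Let $\Omega_{1}\Subset\Omega_{2}\Subset\cdots$ be smooth strictly pseudoconvex domains exhausting $\Omega$. Extend $f$ continuously to $\overline\Omega$, and choose smooth functions $f_{\nu}$ converging to $f$ uniformly on $\overline\Omega$, with $|f_{\nu}|\leq K$. Theorem~\ref{main} gives complete solutions $(\omega_{\nu},h_{\nu})$ on $\Omega_{\nu}$ with $h_{\nu}=f_{\nu}$ on $\p\Omega_{\nu}$, and $|h_{\nu}|\leq K$. Below, constants depend only on $\Omega$ and $K$.

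Let $U_{\nu}$ be the potential of $\omega_{\nu}$ in~\eqref{loc}, taken in the coordinates of $\CC^{n}$. Let $V_{\nu}$ be the logarithm of the determinant of the Cheng--Yau metric of $\Omega_{\nu}$. Then $\det\big((V_{\nu})_{j\bar k}\big)=e^{V_{\nu}}$, and $V_{\nu}\to+\infty$ at $\p\Omega_{\nu}$. By~\eqref{c4},
\begin{equation}\label{d1}
|U_{\nu}-V_{\nu}|\,\leq\,K\,.
\end{equation}
Comparing the two equations at a minimum point of $V_{\nu}-V_{\nu+1}$, we see that $V_{\nu+1}\leq V_{\nu}$ on $\Omega_{\nu}$. If $d$ is the Euclidean distance to $\p\Omega$, we also have
\begin{equation}\label{d2}
V_{\nu}\,\geq\,-\log d-C\quad\hbox{on }\Omega_{\nu}\,.
\end{equation}

This is a weak form of an estimate in~\cite{my}, and we include a proof. Let $\tau=-\log d+|z|^{2}+C_{0}$, with $C_{0}$ chosen so that $\tau\geq2$, and let $G(y)=y+1/y$ for $y>1$. The function $V_{\nu}-G(\tau)$ attains its minimum $\mu$ at some $x\in\Omega_{\nu}$. Then $\Theta=G^{-1}(V_{\nu}-\mu)$ is smooth and touches $\tau$ from above at $x$. Since $-\log d$ is plurisubharmonic, $\ddb\Theta\geq\omega_{E}$ at $x$. If $q\in\p\Omega$ is a nearest point to $x$, then $\Theta-|z|^{2}-C_{0}$ also touches $-\log|z-q|$ from above at $x$. These two functions have the same gradient there, so $1+|\p\Theta|_{\omega_{E}}^{2}\geq c\,d^{-2}$ at $x$. Using $G'(\tau)\geq3/4$ and $G''(\tau)=2\tau^{-3}$, we get at $x$
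$$
e^{V_{\nu}}\,=\,\det\big(G'\Theta_{j\bar k}+G''\Theta_{j}\Theta_{\bar k}\big)\,\geq\,c\,\tau^{-3}d^{-2}\,\geq\,c'e^{\tau}\,.
$$
Hence $\mu\geq-C$, which proves~\eqref{d2}.

It follows that the functions $U_{\nu}$ are locally uniformly bounded. Estimate~\eqref{c5}, with $\sigma=\omega_{E}$ and $\chi=|z|^{2}$, gives $\omega_{\nu}\geq c\,\omega_{E}$. Since the determinant of $\omega_{\nu}$ is $e^{U_{\nu}-h_{\nu}}$, the metrics are also locally uniformly bounded above. By the local estimates for~\eqref{loc}, a subsequence of $(U_{\nu},h_{\nu})$ converges smoothly on compact sets to a solution $(U,h)$ of~\eqref{loc}. Then $\omega=\ddb U$ is a K\"ahler metric on $\Omega$ satisfying~\eqref{eq} and~\eqref{eq1}, and $|h|\leq K$.

By~\eqref{d1} and~\eqref{d2}, there is a constant $A$ with $U_{\nu}+A\geq1$ for all $\nu$, and $U\to+\infty$ at $\p\Omega$. We apply Lemma~\ref{pot} to $U_{\nu}+A$ and pass to the limit. Thus $\log(U+A)$ is a proper function with bounded gradient, and $\omega$ is complete.

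Let $q$ be a peak point with peak function $\chi$, and let $\eps>0$. For some $A'>0$ and all large $\nu$, we have $|f_{\nu}-f(q)|\leq\eps-A'\chi$ on $\overline\Omega$. Plurisubharmonic functions are subharmonic for every K\"ahler metric, so $|h_{\nu}-f(q)|\leq\eps-A'\chi$ on $\Omega_{\nu}$. The same bound holds for $h$ on $\Omega$, and hence $h(z)\to f(q)$ as $z\to q$. This proves Theorem~\ref{general}.

\smallskip

We turn to Corollary~\ref{answer}. The set $\Gamma$ of strictly pseudoconvex points of $\p\Omega$ is open, and it contains any point of $\overline\Omega$ farthest from the origin. For $q\in\Gamma$, the Levi polynomial $\ell$ of a suitable defining function is holomorphic and satisfies
$$
\ell(q)=0\,,\qquad d\ell(q)\neq0\,,\qquad\Rea\ell\leq-c\,|z-q|^{2}\ \hbox{ on }\overline\Omega\cap B(q,r)
$$
for some $c,r>0$. The function $\max\{\Rea\ell,-cr^{2}/4\}$, extended by a constant, shows that $q$ is a peak point.

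Fix $q\in\Gamma$. We claim that a pluriharmonic function $p$ on $\Omega$ which tends to zero at all boundary points near $q$ vanishes identically. We may take $r$ so small that this holds on $\p\Omega\cap B(q,r)$ and that $d\ell\neq0$ on $B(q,r)$. If $z\in\Omega$ is close to $q$, then $\{\ell=\ell(z)\}\cap\Omega\cap B(q,r)$ is a complex manifold of dimension $n-1\geq1$ contained in $B(q,r/2)$. Its boundary therefore lies in $\p\Omega$, and the maximum principle gives $p(z)=0$. The claim follows by real analyticity.

Consider the infinite dimensional space of continuous functions on $\p\Omega$ with compact support in $\Gamma\setminus\{q\}$. To each such $f$ associate a solution given by Theorem~\ref{general}. If $f$ and $f'$ give the same metric, the difference of the Ricci potentials is pluriharmonic, and the claim gives $f=f'$. If the metric of $f$ is Einstein, then $h$ itself is pluriharmonic, and the claim gives $f=0$. This proves Corollary~\ref{answer}.

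\section{Appendix}

We prove the maximum principle used in Section~\ref{sec:est}. Here $\Delta$ is the Riemannian Laplacian. On a K\"ahler manifold it is twice the operator used above, which does not affect the conclusions.

\begin{prop}\label{app}
Let $(M,g)$ be a complete Riemannian manifold of real dimension $m\geq3$. Suppose that a smooth function $P\geq1$ satisfies
$$
\Delta P\,\geq\,c_{0}\big(|\Ric|^{2}+P^{2}\big)-C_{0}P
$$
for some constants $c_{0},C_{0}>0$. Then $P\leq2C_{0}/c_{0}$. Moreover, if $a,b>0$ and a smooth function $v\geq0$ satisfies $\Delta v\geq v(av-b)$ on $\{av>b\}$, then $av\leq b$ on $M$.
\end{prop}

\begin{proof}
We start with a local statement. Let $R\geq4$, and suppose that on a geodesic ball $B(x,R)$ there is a smooth function $p$ with
\begin{equation}\label{a1}
0\leq p\leq4\,,\qquad\Delta p\geq c_{1}|\Ric|^{2}-C_{1}\,.
\end{equation}
We claim that every $v$ satisfying the hypothesis of the proposition on this ball obeys
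\begin{equation}\label{a2}
a\,v(x)\,\leq\,b+C_{2}/R\,,\qquad C_{2}=C_{2}(m,c_{1},C_{1})\,.
\end{equation}

Let $\psi=-\frac{1}{2m}\log(5-p)$. By~\eqref{a1} and Young's inequality,
$$
\Delta\psi\,=\,\frac{\Delta p}{2m(5-p)}+2m|\nabla\psi|^{2}\,\geq\,|\Ric|+2m|\nabla\psi|^{2}-C\,,
$$
where $C$ denotes constants depending only on $m$, $c_{1}$ and $C_{1}$. Set $\tilde g=e^{-2\psi}g$ and $\xi=-(m-2)\psi$, and note that $g\leq\tilde g\leq2g$. The conformal transformation laws read
\begin{eqnarray*}
\widetilde{\Ric}&=&\Ric+(m-2)\big(\nabla^{2}\psi+d\psi\otimes d\psi\big)+\big(\Delta\psi-(m-2)|\nabla\psi|^{2}\big)g\,,\\
\tilde\nabla^{2}\psi&=&\nabla^{2}\psi+2\,d\psi\otimes d\psi-|\nabla\psi|^{2}g\,.
\end{eqnarray*}
Consequently
$$
\widetilde{\Ric}+\tilde\nabla^{2}\xi-\tfrac{1}{m-2}\,d\xi\otimes d\xi\,=\,\Ric+(\Delta\psi)\,g-2(m-2)\,d\psi\otimes d\psi\,\geq\,-C\tilde g\,.
$$
The left hand side is the $(m-2)$--Bakry--\'Emery Ricci tensor of $(\tilde g,\xi)$. The associated weighted Laplacian is $\tilde\Delta-\tilde g(\tilde\nabla\xi,\tilde\nabla\,\cdot\,)=e^{2\psi}\Delta$.

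Let $\tilde r$ be the $\tilde g$--distance from $x$ in $B(x,R)$. Since $\tilde g\geq g$, the set $\{\tilde r\leq R/2\}$ is compact, and its points are joined to $x$ by minimizing geodesics. The weighted Laplacian comparison theorem~\cite[Theorem A.1]{ww} gives $\Delta\tilde r\leq C$ on $\{1\leq\tilde r\leq R/2\}$. At cut points this holds for the smooth upper supports provided by Calabi's trick.

Choose a smooth nonincreasing $\zeta$ with $\zeta=1$ on $[0,1/4]$, $\zeta=0$ on $[1/2,\infty)$ and $(\zeta')^{2}\leq C\zeta$. The cutoff $\eta=\zeta(\tilde r/R)$ satisfies
$$
\Delta\eta\geq-C/R\,,\qquad|\nabla\eta|^{2}\leq C\eta/R^{2}
$$
in the sense of smooth lower supports. Consider a positive maximum of $\eta v$. If $av\leq b$ there, then~\eqref{a2} is clear. Otherwise, at that point,
$$
0\,\geq\,\eta\Delta v+v\Delta\eta-2v\,\eta^{-1}|\nabla\eta|^{2}\,\geq\,v\big(a\eta v-b-C/R\big)\,,
$$
and~\eqref{a2} follows again.

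To bound $P$, let $C_{2}$ correspond to $c_{1}=c_{0}$ and $C_{1}=4C_{0}$, and fix $R\geq4$ with $C_{2}/R\leq c_{0}/2$. Given $x_{0}\in M$, there is a point $x$ such that
$$
P_{0}:=P(x)\geq P(x_{0})\,,\qquad P\leq4P_{0}\ \hbox{ on }B\big(x,R/\sqrt{P_{0}}\,\big)\,.
$$
This is the doubling argument of~\cite{pqs}. If there were no such point, we could construct a sequence with $P(x_{k+1})>4P(x_{k})$ and $d(x_{k},x_{k+1})\leq R/\sqrt{P(x_{k})}$. It would be a Cauchy sequence along which $P\to\infty$, contradicting completeness.

With respect to the metric $P_{0}\,g$, the function $p=P/P_{0}$ satisfies
$$
\Delta p\,\geq\,c_{0}|\Ric|^{2}+p\,\big(c_{0}p-C_{0}/P_{0}\big)\,,
$$
and $p\leq4$ on the ball of radius $R$ about $x$. So~\eqref{a1} holds, and~\eqref{a2} with $v=p$ gives $c_{0}\leq C_{0}/P_{0}+c_{0}/2$. Thus $P(x_{0})\leq P_{0}\leq2C_{0}/c_{0}$.

Finally, for the original metric, $p=P/\sup P$ satisfies~\eqref{a1} on all of $M$ with suitable constants. Letting $R\to\infty$ in~\eqref{a2} proves the second assertion.
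\end{proof}

\end{document}
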